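\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\def\Hom{\operatorname{Hom}}
\def\Disc{\operatorname{Disc}}
\def\Ad{\operatorname{Ad}}
\def\gr{\operatorname{gr}}
\def\pr{\operatorname{pr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\C{\mathbb{C}}\def\R{\mathbb{R}}\def\N{\mathbb{N}}
\def\g{\mathfrak{g}}\def\h{\mathfrak{h}}\def\fj{\mathfrak{j}}
\def\e{\varepsilon}
\def\md{m_{\mathrm{disc}}}\def\ms{m_{\mathrm{sm}}}
\def\Md{M^{\mathrm{disc}}}\def\Ms{M^{\mathrm{sm}}}

\begin{document}
\title{Piecewise polynomiality of discrete spectra
in branching laws of unitary representations}
\author{Claude}
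\date{Autonomous unpublished manuscript}
\maketitle

\noindent
MSC 2020: Primary 22E46; Secondary 22E45, 22D10, 14F10.

\begin{abstract}
For an arbitrary pair $G\supset G'$ of real reductive linear groups, we
prove that the discrete multiplicities in unitary branching laws are
piecewise polynomial along translation families, such as the
representations $A_{\mathfrak q}(\lambda)$ attached to elliptic orbits.
Their support is defined by finitely many linear inequalities and
congruences. Continuous spectrum and infinite multiplicities are allowed.
We prove the same for symmetry breaking operators between smooth
representations. The main new tool is a translation principle for the
discrete components of a unitary restriction.
\end{abstract}

\section{Introduction and main results}

This article describes how the discrete part of a unitary branching law
$\Pi|_{G'}$ varies with the parameters, in the following generality:
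\begin{enumerate}
\item[$\bullet$]
$G_\C\supset G'_\C$ are connected reductive algebraic groups defined over
$\R$, and $G\supset G'$ are open subgroups of their groups of real points;
\item[$\bullet$]
$\Pi$ runs over the unitary representations attached to elliptic orbits of
a given type, or over any other unitary family produced by translation
functors.
\end{enumerate}
We write $\Disc(\Pi|_{G'})$ for the set of irreducible unitary
representations of $G'$ that embed in the Hilbert space $\Pi$.

Our starting point is Kobayashi's theorem \cite{K21} on the minimal
elliptic orbits of $O(p,q)$ and the subgroup $O(p',q')\times O(p'',q'')$.
There the restriction of $\Pi_\lambda$ usually has continuous spectrum.
Its discrete components form three series with parameters
$(\lambda',\lambda'')$, subject respectively to
\begin{equation}\label{eqn:K}
\lambda''-\lambda'-\lambda-1\in2\N,\quad
\lambda-\lambda'-\lambda''-1\in2\N,\quad
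\lambda'-\lambda''-\lambda-1\in2\N .
\end{equation}
These conditions come from a hypergeometric equation. We show that
conditions of the same kind govern the discrete spectrum for all $G$ and
$G'$.

A \emph{translation family} $\{\Pi_\lambda\}_{\lambda\in\Lambda^+}$ consists
of the translates of one irreducible representation by the dominant
elements of a lattice $\Lambda$ of weights (Definition~\ref{def:family}).
It is \emph{unitary} if all its members are unitarizable. The modules
$A_{\mathfrak q}(\lambda)$ in the good range are the basic example. Any
single irreducible unitary representation is another, with $\Lambda=0$.
Given families $\{\Pi_\lambda\}_{\lambda\in\Lambda^+}$ for $G$ and
$\{\pi_\nu\}_{\nu\in\Lambda'^+}$ for $G'$, we set
\begin{align*}
\md(\lambda,\nu)&:=\dim\Hom_{G'}(\pi_\nu,\Pi_\lambda|_{G'}),\\
\ms(\lambda,\nu)&:=\dim\Hom_{G'}(\Pi_\lambda^\infty|_{G'},\pi_\nu^\infty).
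\end{align*}
Both take values in $\N\cup\{\infty\}$. The first counts continuous
homomorphisms of Hilbert spaces. It is defined when $\{\Pi_\lambda\}$ is
unitary, and is $0$ if $\pi_\nu$ is not unitarizable. The second counts
continuous homomorphisms of Casselman--Wallach globalizations.

A \emph{linear set} in a lattice is a set
$\gamma_0+\N\gamma_1+\dots+\N\gamma_k$ with $\gamma_1,\dots,\gamma_k$
linearly independent. A finite union of linear sets is \emph{semilinear}.
The semilinear sets are exactly the Boolean combinations of sets defined by
rational linear inequalities and congruences. We call a function
\emph{piecewise polynomial} if its domain is a finite disjoint union of
linear sets, on each of which it is identically $0$, identically $\infty$,
or a nowhere vanishing polynomial.

Our first main result is the following.

\begin{theorem}\label{thm:disc}
Let $\{\Pi_\lambda\}$ be a unitary translation family for $G$, and
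$\{\pi_\nu\}$ any translation family for $G'$. Then $\md$ is piecewise
polynomial on $\Lambda^+\times\Lambda'^+$. In particular,
\[
\{(\lambda,\nu):\pi_\nu\in\Disc(\Pi_\lambda|_{G'})\}
\]
is a semilinear set.
\end{theorem}

The proof has three steps. First, we realize the multiplicities as the
dimensions of quotients of one graded vector space $M$
(Section~\ref{sec:scheme}). Second, we show that $M$ is finitely generated
over an algebra of operators that shift $(\lambda,\nu)$
(Section~\ref{sec:fg}). Third, we prove that these operators are compatible
with the discrete spectrum when $\nu$ is far from certain walls
(Section~\ref{sec:translation}). The last step is the heart of the matter.
The shift operators are unbounded, and a discrete component may contain no
nonzero smooth vector of $\Pi_\lambda$ \cite[Cor.~6.5]{K21}. So they cannot
simply be applied to it. We compare spectral measures instead.

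\begin{example}\rm
All the alternatives in Theorem~\ref{thm:disc} occur. In \eqref{eqn:K} the
multiplicities are $0$ and $1$. For $SU(3)\supset SO(3)$, the representation
of dimension $(n+1)^3$ contains the one of dimension $2n+1$ exactly
$[n/2]+1$ times. For $SO(5,\C)\supset SO(3,2)$ there are infinite discrete
multiplicities. See \cite[Sect.~7]{K21}.
\end{example}

Let $\mathfrak c$ be a coset of the weight lattice of $G'_\C$. We denote by
$\Disc_{\mathfrak c}(\Pi|_{G'})$ the set of discrete components whose
infinitesimal character is represented in $\mathfrak c$. For instance, one
coset accounts for all representations with the infinitesimal character of
a finite-dimensional $G'_\C$-module. The next corollary gives the general
form of the answers to \cite[Question~6.1 (1), (2)]{K21}, one coset at a
time.

\begin{corollary}\label{cor:coset}
Let $\{\Pi_\lambda\}$ be a unitary translation family, and fix
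$\mathfrak c$.
\begin{enumerate}
\item[\rm(1)]
There are finitely many translation families $\{\pi^i_\nu\}$ and linear sets
$S_i$ such that, for every $\lambda$,
\[
\Disc_{\mathfrak c}(\Pi_\lambda|_{G'})
=\bigcup_i\{\pi^i_\nu:(\lambda,\nu)\in S_i\}.
\]
On each $S_i$ the multiplicity is a polynomial or $\infty$.
\item[\rm(2)]
The $\lambda$ for which this set is empty form a semilinear set. So do the
$\lambda$ for which it is finite.
\item[\rm(3)]
There is a constant $c$ such that, whenever the set is finite, the
infinitesimal characters of its members have norm at most $c(1+|\lambda|)$.
\end{enumerate}
\end{corollary}

Our second main result concerns symmetry breaking operators. It needs no
unitarity.

\begin{theorem}\label{thm:sm}
For any translation families for $G$ and $G'$, the function $\ms$ is
piecewise polynomial on $\Lambda^+\times\Lambda'^+$.
\end{theorem}

In both theorems, the directions of the walls between the large regions of
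polynomiality depend neither on the representations nor on the real forms
(Theorem~\ref{thm:fence}).

\medskip
The dependence of multiplicities on parameters has been studied in several
settings:
\begin{enumerate}
\item[$\bullet$]
For compact $G$, piecewise quasi-polynomiality is classical; see Heckman
\cite{He} and Meinrenken--Sjamaar \cite{MS}. Its proof by invariant theory
is the model for Section~\ref{sec:fg}.
\item[$\bullet$]
For admissible restrictions in the sense of Kobayashi \cite{K94}, there are
multiplicity formulas for discrete series by Duflo--Vargas \cite{DV} and
Paradan \cite{Pa}, and results on $A_{\mathfrak q}(\lambda)$ by Oshima
\cite{Os}. These restrictions have no continuous spectrum.
\item[$\bullet$]
When continuous spectrum is present, the discrete part has been computed for
particular pairs and representations, as in \cite{K21} and the works cited
there.
\item[$\bullet$]
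For smooth representations of multiplicity-one pairs of corank one,
Kobayashi--Speh \cite{KS}, Harris--Kobayashi--Speh \cite{HKS} and Kobayashi
\cite{K26} study the stability of $\ms$ under translation. They obtain
explicit walls, called \emph{fences}. For their pairs these results are
sharper than Theorem~\ref{thm:sm}, which applies to all pairs.
\end{enumerate}
Shifting a symmetry breaking operator by a finite-dimensional
representation is a known device; see \cite{FO,KS}. The use of holonomic
${\mathcal D}$-modules to control Zuckerman-type functors in branching
problems follows Kitagawa \cite{Ki}. The peak function argument in
Section~\ref{subsec:peak} is adapted from the theory of uniform algebras.

We do not compute the linear sets in Theorem~\ref{thm:disc}, and we make no
assertion about the continuous part of the restriction.

\medskip\noindent
{\bf Notation.}\enspace
$\N=\{0,1,2,\dots\}$. We fix a Cartan involution $\theta$ of $G$ preserving
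$G'$, with maximal compact subgroups $K\supset K'$. The complexified Lie
algebras are $\g\supset\g'$.

\section{Translation families of irreducible representations}

This section applies to both $G$ and $G'$. We state it for $G$.

\subsection{Definition and examples}

Fix a Cartan subalgebra $\fj$ of $\g$ and a system of positive roots. Let
$W$ be the Weyl group and $\Lambda_G\subset\fj^*$ the weight lattice of
$G_\C$. Real and imaginary parts, and complex conjugation, refer to the real
form $\Lambda_G\otimes\R$. We take an invariant bilinear form
$\langle\,,\rangle$ that is positive definite on $\Lambda_G\otimes\R$, and
write $|\cdot|$ for the associated Hermitian norm. Let $F_\mu$ be the
irreducible $G_\C$-module with highest weight $\mu$.

We identify the center ${\mathfrak Z}(\g)$ of $U(\g)$ with $\C[\fj^*]^W$. If
it acts locally finitely on a module, $\pr_\xi$ denotes the projection to
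the primary component for $\xi$. By Kostant's theorem, if $V$ has
generalized infinitesimal character $\xi$ and $F$ is finite-dimensional,
then the primary components of $F\otimes V$ belong to the characters
$\xi+\mu$, with $\mu$ a weight of $F$. A root is \emph{singular} for $\xi$
if it is orthogonal to $\Re\xi$.

\begin{lemma}\label{lem:norm}
Suppose that $x=\Re\xi$ is dominant, and that $\mu\in\Lambda_G$ is dominant
and orthogonal to the singular roots. For every weight $\mu'\ne\mu$ of
$F_\mu$,
\[
|x+\mu'|<|x+\mu|,\qquad |x+\mu-\mu'|>|x|.
\]
\end{lemma}

\begin{proof}
The difference $\beta=\mu-\mu'$ is a nonzero sum of positive roots, and
$|\mu'|\le|\mu|$. If $\langle x,\beta\rangle=0$, these roots are singular,
so $|\mu'|^2=|\mu|^2+|\beta|^2$. This is impossible. Hence
$\langle x,\beta\rangle>0$, which gives both inequalities.
\end{proof}

\begin{definition}\label{def:family}\rm
Let $V$ be an irreducible $(\g,K)$-module with infinitesimal character
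$\xi$, chosen with $\Re\xi$ dominant. Let $\Lambda\subset\Lambda_G$ be a
sublattice orthogonal to the singular roots, and $\Lambda^+$ its set of
dominant elements. The \emph{translation family} with base $V$ is
\[
V_\lambda:=\pr_{\xi+\lambda}(F_\lambda\otimes V),
\qquad\lambda\in\Lambda^+ .
\]
\end{definition}

The weights $\xi$ and $\xi+\lambda$ have the same singular roots. By the
translation principle \cite[Ch.~VII]{KV}, $V\mapsto V_\lambda$ is therefore
a bijection between the irreducible modules with these two infinitesimal
characters. The contragredients of the members of a family again form a
family, after $\lambda$ is replaced by $-w_0\lambda$, where $w_0$ is the
longest element of $W$.

\begin{example}\rm
Let $\mathfrak q=\mathfrak l+\mathfrak u$ be a $\theta$-stable parabolic
subalgebra, and $Z$ an irreducible unitarizable
$(\mathfrak l,L\cap K)$-module in the good range. Let $\Lambda$ be the
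lattice of algebraic characters of $L_\C$ that are unitary on $L$. Then the
cohomologically induced modules ${\mathcal R}_{\mathfrak q}(Z\otimes\C_\lambda)$,
$\lambda\in\Lambda^+$, form a unitary translation family
\cite[Chs.~VII--IX]{KV}. For $\dim Z=1$ they are the modules
$A_{\mathfrak q}(\lambda)$.
\end{example}

\subsection{Multiplication maps}

The Cartan product makes $C_\Lambda:=\bigoplus_{\lambda\in\Lambda^+}F_\lambda$
a commutative graded algebra with an action of $G_\C$. It is finitely
generated, because $\Lambda^+$ is a finitely generated monoid.

\begin{lemma}\label{lem:mult}
The space $\bigoplus_\lambda V_\lambda$ is a quotient of the
$C_\Lambda$-module $C_\Lambda\otimes V$. In particular, there are surjective
$(\g,K)$-homomorphisms $F_\mu\otimes V_\lambda\to V_{\lambda+\mu}$, written
$f\otimes v\mapsto fv$.
\end{lemma}

\begin{proof}
Write $F_\lambda\otimes V=V_\lambda\oplus J_\lambda$, where $J_\lambda$ is
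the sum of the other primary components. We must show that the Cartan
product sends $F_\mu\otimes J_\lambda$ into $J_{\lambda+\mu}$.

For dominant $y$, let $O(y)$ be the convex hull of $Wy$. Then
$O(y)+O(y')=O(y+y')$. Put $x=\Re\xi$. By Lemma~\ref{lem:norm}, the real part
of each infinitesimal character in $J_\lambda$ is a non-extreme point of
$O(x+\lambda)$. The real part of each one in $F_\mu\otimes J_\lambda$ is
then a non-extreme point of $O(x+\lambda+\mu)$. Hence $\xi+\lambda+\mu$ does
not occur there.
\end{proof}

It follows that $\{V_{\lambda_1+\lambda}\}_{\lambda\in\Lambda_1^+}$ is a
translation family for any $\lambda_1\in\Lambda^+$ and any sublattice
$\Lambda_1\subset\Lambda$. We combine this with Gordan's lemma: the lattice
points of a rational polyhedron form a finite union of translates of the
monoid of lattice points in its recession cone.

\begin{lemma}\label{lem:cover}
The irreducible modules whose infinitesimal character is represented in a
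given coset $\mathfrak c$ of $\Lambda_G$ are the members of finitely many
translation families.
\end{lemma}

\begin{proof}
The representatives with dominant real part lie in the finitely many cosets
$w\mathfrak c$. In one such coset, consider those with a prescribed set $S$
of singular simple roots. They form a finite union of translates
$\xi_i+(\Lambda_G\cap S^\perp)^+$. Finitely many irreducible modules have
infinitesimal character $\xi_i$, and translation is a bijection.
\end{proof}

\section{General scheme}\label{sec:scheme}

\subsection{Hilbert functions}

Semilinear sets are closed under Boolean operations and projections
\cite{GS}, and each is a finite disjoint union of linear sets \cite{ES}.
Consequently, sums of piecewise polynomial functions are piecewise
polynomial. A function is also piecewise polynomial if it is so on each of
finitely many sets that cover its domain.

Let $\gamma_1,\dots,\gamma_s$ be elements of a lattice. For
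$S\subset\{1,\dots,s\}$ put
\[
p_S(\gamma):=\#\Bigl\{a\in\N^S:\sum_{i\in S}a_i\gamma_i=\gamma\Bigr\}.
\]
Its support is the monoid generated by the $\gamma_i$, $i\in S$, which is
semilinear. If these vectors satisfy a nontrivial relation with coefficients
in $\N$, then $p_S=\infty$ on the support. Otherwise $p_S$ is a vector
partition function. It then agrees with a quasi-polynomial on each closed
chamber of the subdivision defined by the cones on subsets of these vectors
\cite{St}. In both cases $p_S$ is piecewise polynomial.

\begin{lemma}\label{lem:hilb}
Let $B$ be a commutative graded algebra generated by elements of degrees
$\gamma_1,\dots,\gamma_s$, and $L$ a finitely generated graded $B$-module.
Then $\dim L_\gamma$ is a finite sum $\sum_jp_{S_j}(\gamma-\delta_j)$.
\end{lemma}

\begin{proof}
Present $L$ as a graded quotient of a free module over
$\C[x_1,\dots,x_s]$, and choose a monomial order. The standard monomials
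form a homogeneous basis of $L$. The complement of a monomial submodule is a
finite disjoint union of sets $\{x^ab_j:a\in\N^{S_j}\}$, with $b_j$ a
monomial. Take $\delta_j=\deg b_j$.
\end{proof}

\subsection{Multiplicities as dimensions of quotients}

Fix two translation families $\{\Pi_\lambda\}$ and $\{\pi_\nu\}$. Let
$V_\lambda$ be the $(\g,K)$-module of $\Pi_\lambda$, and $\sigma_\nu$ the
contragredient $(\g',K')$-module of $\pi_\nu$. After relabelling $\nu$ by
$-w_0$, we may suppose that $\{\sigma_\nu\}_{\nu\in\Lambda'^+}$ is a
translation family. From now on $\xi$ is the parameter of its base
$\sigma_0$. Thus $\pi_\nu$ has infinitesimal character $-\xi-\nu$. Consider
the coinvariants
\[
M:=\bigoplus_{\lambda,\nu}M_{\lambda,\nu},\qquad
M_{\lambda,\nu}:=(V_\lambda\otimes\sigma_\nu)_{\g',K'} .
\]

Each continuous $G'$-homomorphism $\Pi_\lambda^\infty\to\pi_\nu^\infty$
defines a linear form on $M_{\lambda,\nu}$, and is determined by it. Let
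$\Ms_{\lambda,\nu}$ be the quotient by the common kernel of these forms.
Then $\dim\Ms_{\lambda,\nu}=\ms(\lambda,\nu)$.

For a unitary representation of $G'$ and an infinitesimal character $\eta$,
let $E_\eta$ be the orthogonal projection to the closed span of the
irreducible subrepresentations with infinitesimal character $\eta$. If the
family $\{\Pi_\lambda\}$ is unitary, we define a second quotient of
$M_{\lambda,\nu}$ by
\[
\Md_{\lambda,\nu}:=(E_{-\xi-\nu}V_\lambda\otimes\sigma_\nu)_{\g',K'} .
\]

\begin{lemma}\label{lem:dim}
$\dim\Md_{\lambda,\nu}=\md(\lambda,\nu)$.
\end{lemma}

\begin{proof}
Put $\eta=-\xi-\nu$. Finitely many irreducible unitary representations $\pi$
have infinitesimal character $\eta$. The space of $K'$-finite vectors in
$E_\eta\Pi_\lambda$ is the algebraic sum
$\bigoplus_\pi\pi_{K'}\otimes{\mathcal M}_\pi$, where ${\mathcal M}_\pi$ is
the Hilbert multiplicity space. By Schur's lemma, its submodule
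$E_\eta V_\lambda$ has the form
$\bigoplus_\pi\pi_{K'}\otimes{\mathcal M}^0_\pi$. Since $V_\lambda$ is
dense, ${\mathcal M}^0_\pi$ is dense in ${\mathcal M}_\pi$, and so has the
same dimension in $\N\cup\{\infty\}$. Finally,
$(\pi_{K'}\otimes\sigma_\nu)_{\g',K'}$ is one-dimensional if
$\pi\simeq\pi_\nu$, and is zero otherwise.
\end{proof}

\section{Shift operators and finite generation}\label{sec:fg}

\subsection{The algebra of shift operators}

Put $H:=G'_\C$ and $C:=C_\Lambda\otimes C_{\Lambda'}$. Let
\[
A:=C\rtimes U(\g)
\]
be the smash product, where $\g$ acts on the factor $C_\Lambda$. It is
graded by $\Lambda^+\times\Lambda'^+$, and $H$ acts on it diagonally. By
Lemma~\ref{lem:mult}, $A$ acts on $\bigoplus V_\lambda\otimes\sigma_\nu$.
The subalgebra $A^H$ commutes with the diagonal action of $(\g',K')$.
Therefore $M$ is a graded $A^H$-module.

Explicitly, let $D\in A^H$ have degree $(\mu,\e)$. Write
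$D=\sum_id_i\otimes f_i$, where $d_i\in F_\mu\otimes U(\g)$ and the $f_i$
form a basis of the $H$-module $F_\e$. Then
\begin{equation}\label{eqn:phi}
\varphi_D\colon V_\lambda\to V_{\lambda+\mu}\otimes F_\e,\qquad
v\mapsto\sum_id_iv\otimes f_i,
\end{equation}
is a $(\g',K')$-homomorphism, and
$D(v\otimes u)=\sum_id_iv\otimes f_iu$ for $u\in\sigma_\nu$.

For the filtration coming from $U(\g)$ we have $\gr A=C\otimes S(\g)$, a
finitely generated commutative algebra. As $H$ is reductive,
$\gr(A^H)=(\gr A)^H$ is finitely generated. We fix elements
$D_1,\dots,D_s\in A^H$, homogeneous of degrees $\gamma_i=(\mu_i,\e_i)$,
whose symbols generate it. They generate $A^H$, and they depend only on
$G_\C$, $G'_\C$, $\Lambda$ and $\Lambda'$.

\begin{theorem}\label{thm:fg}
The $A^H$-module $M$ is finitely generated. If $\overline M$ is a graded
quotient of this module, then $\dim\overline M_\gamma$ is a finite sum
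$\sum_jp_{S_j}(\gamma-\delta_j)$. In particular it is piecewise polynomial.
\end{theorem}

The difficulty is that $H$ does not act on $V_\lambda\otimes\sigma_\nu$. We
first replace the coinvariants by the invariants of an algebraic
$H$-module.

\subsection{From coinvariants to invariants}

Let $\widetilde\g=\g\oplus\g'$, let $\h\subset\widetilde\g$ be the diagonal
copy of $\g'$, and put $\widetilde V=V_0\otimes\sigma_0$. On the space
$\C[H]\otimes\widetilde V$ of regular functions $f\colon H\to\widetilde V$,
define
\begin{align*}
(Xf)(h)&=(\Ad(h)^{-1}X)f(h)&&(X\in\widetilde\g),\\
(h_1f)(h)&=f(h_1^{-1}h)&&(h_1\in H),\\
(Y*f)(h)&=Y(f(h))+\tfrac d{dt}\big|_{t=0}f(he^{tY})&&(Y\in\h).
\end{align*}
The third action commutes with the first two. Let $N$ be the space of
coinvariants for the third action; this is the Bernstein functor. Since $H$
is unimodular, the differential of the $H$-action on $N$ is the restriction
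of the $\widetilde\g$-action.

Evaluation at the identity identifies
$(C\otimes\C[H]\otimes\widetilde V)^H$ with $C\otimes\widetilde V$. It is
$A^H$-linear, and carries the action $*$ to the diagonal action of $\h$.
Taking $H$-invariants is exact, so we obtain an isomorphism of graded
$A^H$-modules
\begin{equation}\label{eqn:inv}
(C\otimes N)^H\simeq(C\otimes\widetilde V)_\h .
\end{equation}

\begin{proposition}\label{prop:N}
The module $N$ is finitely generated over $U(\g)$.
\end{proposition}

\begin{proof}
We use the localization theorem \cite{BB}, and the preservation of
holonomicity under direct images \cite{HTT}. Let ${\mathcal B}$ be the flag
variety of $\widetilde\g$. Choose the sheaf ${\mathcal D}$ of twisted
differential operators for the infinitesimal character of $\widetilde V$
with a dominant parameter. Then the global section functor is exact, and
$\widetilde V=\Gamma({\mathcal B},{\mathcal V})$ for
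${\mathcal V}={\mathcal D}\otimes_{U(\widetilde\g)}\widetilde V$. The sheaf
${\mathcal V}$ is holonomic, because it is coherent and equivariant under
$K_\C\times K'_\C$, which has finitely many orbits on ${\mathcal B}$.

Transport ${\mathcal O}_H\boxtimes{\mathcal V}$ by the automorphism
$(h,x)\mapsto(h,hx)$ of $H\times{\mathcal B}$. As ${\mathcal D}$ is
homogeneous, the result is a holonomic
${\mathcal D}_H\boxtimes{\mathcal D}$-module. Its space of global sections
is $\C[H]\otimes\widetilde V$. On this space $\widetilde\g$ acts as above,
and the left-invariant vector fields on $H$ act by $*$.

The projection $H\times{\mathcal B}\to{\mathcal B}$ is affine. The top
cohomology of the direct image is therefore the sheaf of coinvariants for
these vector fields. It is a holonomic ${\mathcal D}$-module, and by
exactness its space of global sections is $N$. The global sections of a
coherent ${\mathcal D}$-module are finitely generated over
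$U(\widetilde\g)$. Lastly, $U(\widetilde\g)=U(\g)U(\h)$, and $\h$ acts
locally finitely on $N$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fg}]
Choose a finite-dimensional $H$-stable subspace $N_0$ that generates $N$
over $U(\g)$.Then $C\otimes N$ is a quotient of $A\otimes N_0$. By Lemma~\ref{lem:mult}
and \eqref{eqn:inv}, $M$ is a quotient of $(A\otimes N_0)^H$. The graded
module associated with the latter is $(\gr A\otimes N_0)^H$, which is
finitely generated over $(\gr A)^H$ by Hilbert's theorem. Thus $M$ is
finitely generated.

Give $\overline M$ the quotient filtration. Then $\gr\overline M$ is
finitely generated over $(\gr A)^H$, and has the same dimension as
$\overline M$ in each degree $\gamma$. Apply Lemma~\ref{lem:hilb}.
\end{proof}

\subsection{Proof of Theorem \ref{thm:sm}}

Let $D\in A^H$ have degree $(\mu,\e)$, and let
$T\colon\Pi^\infty_{\lambda+\mu}\to\pi^\infty_{\nu+\e}$ be a continuous
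$G'$-homomorphism. The pullback by $D$ of the linear form defined by $T$
corresponds to the map
\[
t\circ(T\otimes1)\circ\varphi_D\colon V_\lambda\to\pi_\nu .
\]
Here $t\colon\pi_{\nu+\e}\otimes F_\e\to\pi_\nu$ is the transpose of the
multiplication map of $\{\sigma_\nu\}$. By the Casselman--Wallach theorem
\cite[Ch.~11]{Wa}, $t$ and the multiplication maps of $\{V_\lambda\}$ extend
continuously to the smooth globalizations. The algebra $U(\g)$ also acts
continuously there. Hence the pullback again comes from a continuous
$G'$-homomorphism. So $\bigoplus\Ms_{\lambda,\nu}$ is a quotient
$A^H$-module of $M$, and Theorem~\ref{thm:fg} applies. \qed

\section{Translation of discrete components}\label{sec:translation}

From now on $\fj$, $W$ and $F_\e$ refer to $G'$. We realize $\fj$ as a
$\theta$-stable fundamental Cartan subalgebra with a $\theta$-stable
positive system, and take $\langle\,,\rangle$ to be $\theta$-invariant. The
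stabilizer of $\e$ in $W$ is denoted by $W_\e$.

An \emph{analytic core} of a unitary representation ${\mathcal H}$ of $G'$
is a dense $(\g',K')$-submodule consisting of $K'$-finite analytic vectors.
For instance, $V_\lambda$ is an analytic core of $\Pi_\lambda|_{G'}$. We
give $F_\e$ an arbitrary inner product.

\begin{theorem}[translation principle]\label{thm:trans}
There is a constant $c_0>0$, depending only on $G'$ and
$\langle\,,\rangle$, with the following property. Let $\e$ be a dominant
weight with $\theta\e=\e$. Let $\xi\in\fj^*$ have dominant real part, and
suppose that
\begin{equation}\label{eqn:deep}
\langle\Re\xi,\alpha\rangle\ge c_0|\e|\,(|\e|+|\Im\xi|)
\end{equation}
for every simple root $\alpha$ with $\langle\e,\alpha\rangle\ne0$. Let
${\mathcal V}_1\subset{\mathcal H}_1$ and
${\mathcal V}_2\subset{\mathcal H}_2$ be analytic cores. Let
$\varphi\colon{\mathcal V}_1\to{\mathcal V}_2\otimes F_\e$ be a
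$\g'$-homomorphism that has an adjoint
$\varphi^*\colon{\mathcal V}_2\otimes F_\e\to{\mathcal H}_1$. Then, for
$v\in{\mathcal V}_1$,
\[
E_{-\xi}v=0\quad\Longrightarrow\quad
\pr_{-\xi}\bigl((E_{-\xi-\e}\otimes1)\varphi v\bigr)=0 .
\]
\end{theorem}

The proof is divided into two parts:
\begin{enumerate}
\item[$\bullet$]
$\varphi$ relates the spectral measures of ${\mathcal H}_1$ and
${\mathcal H}_2$ through a measure that annihilates all polynomials
(Section~\ref{subsec:proof});
\item[$\bullet$]
such a measure has no mass on a certain finite orbit
(Proposition~\ref{prop:peak}).
\end{enumerate}

\subsection{Spectral measures}

For $\eta\in\fj^*$ put $\eta^h:=\theta\bar\eta$. This is the infinitesimal
character of the Hermitian dual of a module with infinitesimal character
$\eta$. Thus the infinitesimal characters of irreducible unitary
representations lie in the $W$-stable set
\[
X:=\{\eta\in\fj^*:\eta^h\in W\eta\}.
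\]
We call a complex measure on $\fj^*$ \emph{tame} if it is carried by a tube
$\{|\Re\eta|\le B\}$ and $e^{a|\eta|}$ is integrable for some $a>0$.
Polynomial multiples and translates of tame measures are tame. For a
polynomial $f$ on $\fj^*$, put
$f^\natural:=\sum_{w\in W}f\circ w\in{\mathfrak Z}(\g')$.

\begin{lemma}\label{lem:meas}
Let $v$ be a $K'$-finite analytic vector of a unitary representation
${\mathcal H}$, and let $y\in{\mathcal H}$. There is a tame measure $\omega$
on $X$ such that, for all polynomials $f$ and all $\eta\in\fj^*$,
\[
\int f\,d\omega=(f^\natural v,y),\qquad
\int_{W\eta}f\,d\omega=f^\natural(\eta)\,(E_\eta v,y).
\]
\end{lemma}

\begin{proof}
The direct integral decomposition of ${\mathcal H}$ gives a
projection-valued measure $E$ on $X/W$ that diagonalizes
${\mathfrak Z}(\g')$. Its atoms are the $E_\eta$, since only finitely many
irreducible representations have a given infinitesimal character. Define
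$\omega$ by $\int f\,d\omega=\int f^\natural\,d(Ev,y)$ for bounded Borel
functions $f$. By the Cauchy--Schwarz inequality, it suffices to check
tameness for $y=v$.

An irreducible unitary representation is a subquotient of a representation
induced from a discrete series $\delta$ and a character $e^\zeta$ of a
cuspidal parabolic subgroup, with $\Re\zeta$ in a fixed bounded set
\cite[Ch.~IV]{BW}. If it contains a given $K'$-type, there are only finitely
many possibilities for $\delta$. So $\omega$ is carried by a tube.

Let $\Omega$ be the Casimir element. On the tube we have
$|\eta|^2\le|\Omega(\eta)|+\mathrm{const}$. As $v$ is analytic,
$\|\Omega^kv\|\le b^{k+1}(2k)!$ for some $b$ and all $k$. Hence
$\int|\eta|^{4k}d\omega\le b_1^{k+1}(4k)!$ for some $b_1$, and
$e^{a|\eta|}$ is integrable for small $a$.
\end{proof}

\begin{lemma}\label{lem:test}
Suppose that a tame measure $\gamma$ annihilates all polynomials. Then it
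annihilates every entire function that decreases rapidly in each tube
$\{|\Re\eta|\le B\}$.
\end{lemma}

\begin{proof}
The function $x\mapsto\int e^{\langle\eta,x\rangle}d\gamma(\eta)$ is
holomorphic for $|\Im x|$ small, and its derivatives vanish at $0$. So it
vanishes for all real $x$. By Fourier inversion and a shift of contour, an
entire function as in the statement equals
$\int g(x)e^{\langle\eta,x\rangle}dx$, where $x$ is real and $g$ decreases
faster than any exponential. Apply Fubini's theorem.
\end{proof}

\subsection{A peak function}\label{subsec:peak}

Let $\e$ be real with $\theta\e=\e$, and put $Y:=X\cup(X+\e)$. A measure on
$Y$ that annihilates polynomials need not vanish. In rank one, $Y$ contains
two parallel vertical lines, and Cauchy's formula gives such measures with
atoms between the lines. The next proposition excludes atoms far from the
walls.

\begin{proposition}\label{prop:peak}
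There is a constant $c_0$, depending only on $W$ and $\langle\,,\rangle$,
with the following property. Suppose that $\nu\in Y$ satisfies
\begin{equation}\label{eqn:far}
|\Re\langle w\nu-\nu,\e\rangle|\ge c_0|\e|\,(|\e|+|\Im\nu|)
\qquad\text{for all }w\in W\setminus W_\e .
\end{equation}
If $\gamma$ is a tame measure on $Y$ that annihilates all polynomials, then
$\gamma(W_\e\nu)=0$.
\end{proposition}

\begin{proof}
We construct a polynomial $\Phi$ and a decomposition $Y=Y_0\cup Y_1$ with
$W_\e\nu\subset Y_0\subset X$, such that
\begin{enumerate}
\item[(a)]
on $Y_0$, $\Phi$ is real and nonnegative, and vanishes exactly on $W_\e\nu$;
\item[(b)]
on $Y_1$, $\Re\Phi$ is bounded below by a positive constant.
\end{enumerate}

{\bf Step 1.}\enspace
Let $n=|W|$, and fix an inner product on $S^n(\fj^*)$. By compactness there
is $a\ge1$ such that
$a^{-1}\prod|\eta_i|\le\|\eta_1\cdots\eta_n\|\le a\prod|\eta_i|$ for all
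$\eta_i\in\fj^*$. Define
\[
U_\eta:=\prod_{w\in W}(w\eta-\nu)\in S^n(\fj^*),\qquad
\Psi(\eta):=(U_\eta,U_{\eta^h}),\qquad
d(\eta):=\operatorname{dist}(\eta,W\nu).
\]
Then $\Psi$ is a $W$-invariant holomorphic polynomial of degree at most
$2n$. On $X$ it equals $\|U_\eta\|^2$, which vanishes only on $W\nu$. If
$\e=0$, we take $\Phi=\Psi$, $Y_0=X$ and $Y_1=\emptyset$. Assume now that
$\e\ne0$.

Choose $0<\delta\le1$ with $a^2((1+\delta)^n-1)\le\frac12$. Expanding the
product gives
\begin{equation}\label{eqn:slow}
\|U_{\eta+e}-U_\eta\|\le\tfrac12\|U_\eta\|
\qquad\text{if }|e|\le\delta\,d(\eta).
\end{equation}
For $\eta\in Y$ we have $\eta^h\in W(\eta+e)$ for some $e$ with
$|e|\le2|\e|$. Indeed, if $\eta=\zeta+\e$ and $\zeta^h=w\zeta$, take
$e=w^{-1}\e-\e$. Therefore $\Psi(\eta)=(U_\eta,U_{\eta+e})$. Put
\[
r:=2\delta^{-1}(|\e|+|\Im\nu|),\qquad
\kappa:=\prod_{w\in W}(r+|w\nu-\nu|).
\]
We claim that, for a constant $b\ge1$ depending only on $a$ and $n$, every
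$\eta\in Y$ satisfies
\begin{equation}\label{eqn:Psi}
\Re\Psi(\eta)\ge\frac{\kappa^2d(\eta)^2}{b\,r^2}
\ \text{ if }d(\eta)\ge r,\qquad
|\Psi(\eta)|\le b\kappa^2\ \text{ if }d(\eta)\le r.
\end{equation}
The second estimate holds because $\eta$ and $\eta+e$ are then within $2r$
of $W\nu$. For the first, \eqref{eqn:slow} gives
$\Re\Psi(\eta)\ge\frac12\|U_\eta\|^2$. To bound $\|U_\eta\|$ we may assume
that $|\eta-\nu|=d(\eta)$. Then $|w\eta-\nu|\ge d(\eta)\ge r$ and
$|w\nu-\nu|\le2|w\eta-\nu|$ for every $w$. Hence
$\prod_w|w\eta-\nu|\ge3^{-n}\kappa\,d(\eta)/r$, and the claim follows.

\medskip
{\bf Step 2.}\enspace
Put
\[
q(\eta):=\frac{\langle\eta-\nu,\e\rangle}{|\e|},\qquad
\Phi:=\Psi+\frac{\kappa^2}{18\,b\,r^2}\,q^2 .
\]
Note that $|\Im q(\eta)|\le d(\eta)+2r$. Condition \eqref{eqn:far} says that
$|\Re q(w\nu)|\ge cr$ for $w\notin W_\e$, where $c=c_0\delta/2$. We choose
$c_0$ so large that $c>4$ and $(c-1)^2\ge18(b^2+1)$. Let $Y_0$ be the set of
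points of $Y$ within distance $r$ of $W_\e\nu$, and $Y_1=Y\setminus Y_0$.

Let $\eta\in Y_1$. If $d(\eta)\ge r$, then $\Re q(\eta)^2\ge-9d(\eta)^2$,
and \eqref{eqn:Psi} gives $\Re\Phi(\eta)\ge\kappa^2/2b$. Otherwise $\eta$ is
within $r$ of $w\nu$ for some $w\notin W_\e$. Then
$\Re q(\eta)^2\ge((c-1)^2-9)r^2$, and again
$\Re\Phi(\eta)\ge\kappa^2/2b$. This proves (b).

Let $\eta\in Y_0$. Since $X$, $Y$ and $q$ are $W_\e$-invariant, we may assume
that $|\eta-\nu|\le r$. One of $\eta$ and $\eta-\e$ lies in $X$. Call it
$\zeta$, and write $\zeta^h=w\zeta$. As $\theta\e=\e$, we have
$\Re\langle w\zeta,\e\rangle=\Re\langle\zeta,\e\rangle$. Hence
\[
|\Re q(w\nu)|\le2|\zeta-\nu|\le4r,
\]
which forces $w\in W_\e$. It follows that $\eta^h=w\eta$. Thus $\eta\in X$,
and $\langle\eta,\e\rangle$ is real. This applies in particular to
$\eta=\nu$. So $q$ is real on $Y_0$, and
$\Phi=\|U_\eta\|^2+\kappa^2q^2/18br^2$ there. Since $q(w\nu)$ vanishes
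exactly for $w\in W_\e$, we obtain (a).

\medskip
{\bf Step 3.}\enspace
Put $\Theta(\eta):=(\langle\eta,\eta\rangle-\langle\nu,\nu\rangle)^{2n}$. It
vanishes on $W\nu$. It is nonnegative on $X$, where
$\langle\eta,\eta\rangle$ is real. In each tube,
$\Theta(\eta)\sim|\Im\eta|^{4n}$ at infinity, so $\Re\Theta$ is bounded
below there. For small $s>0$, the polynomial $\Phi+s\Theta$ therefore
satisfies (a) and (b) on a tube carrying $\gamma$. Moreover
$\deg\Phi\le2n$, so $e^{-k(\Phi+s\Theta)}$ decreases rapidly in every tube
for each $k>0$. By Lemma~\ref{lem:test},
\[
\int e^{-k(\Phi+s\Theta)}\,d\gamma=0 .
\]
Letting $k\to\infty$, we get $\gamma(W_\e\nu)=0$ by dominated convergence.
\end{proof}

\subsection{Proof of Theorem \ref{thm:trans}}\label{subsec:proof}

Take $c_0$ from Proposition~\ref{prop:peak}. Put $\nu_1=-\xi$ and
$\nu_2=-\xi-\e$. We may assume that $\nu_2\in X$, since otherwise
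$E_{\nu_2}=0$. Then $\nu_1\in Y$.

For $w\notin W_\e$, the vector $\e-w^{-1}\e$ is a sum of simple roots and is
not orthogonal to $\e$. So one of these roots is not orthogonal to $\e$. As
\[
\Re\langle w\nu_1-\nu_1,\e\rangle=\langle\Re\xi,\e-w^{-1}\e\rangle,
\]
condition \eqref{eqn:deep} implies \eqref{eqn:far} for $\nu_1$.

\medskip
{\bf Step 1: two expressions for one operator.}\enspace
The center ${\mathfrak Z}(\g')$ acts on ${\mathcal V}_2\otimes F_\e$ in two
commuting ways: diagonally, and on the first factor. Thus a polynomial
$p(\eta,\zeta)$ that is $W$-invariant in each variable acts on it, with
$\eta$ corresponding to the diagonal action. By \cite[Thm.~2.5]{BG},
\begin{equation}\label{eqn:BG}
p\text{ acts by zero if }p(\zeta+\mu,\zeta)=0
\text{ for all $\zeta$ and all weights $\mu$ of $F_\e$}.
\end{equation}

In the products below, $\mu$ runs over the weights of $F_\e$ other than
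$\e$, without multiplicity. By \eqref{eqn:deep}, the singular roots for
$\xi$ are orthogonal to $\e$. Lemma~\ref{lem:norm} then shows that
$\nu_2+\mu\notin W\nu_1$ and $\nu_1-\mu\notin W\nu_2$ for all such $\mu$. We
can therefore choose $z,z'\in{\mathfrak Z}(\g')$ so that the
$W_\e$-invariant polynomials
\[
u(\zeta):=\prod_\mu\bigl(z(\zeta+\e)-z(\zeta+\mu)\bigr),\qquad
u'(\zeta):=\prod_\mu\bigl(z'(\zeta)-z'(\zeta+\e-\mu)\bigr)
\]
do not vanish at $\nu_2$. For a polynomial $f$ on $\fj^*$, define
\begin{align*}
p_f(\eta,\zeta)&:=\sum_{w\in W}f(w\zeta)
  \prod_\mu\bigl(z(\eta)-z(w\zeta+\mu)\bigr),\\
p'_f(\eta,\zeta)&:=\sum_{w\in W}f(w\eta)
  \prod_\mu\bigl(z'(\zeta)-z'(w\eta-\mu)\bigr).
\end{align*}
Both are $W$-invariant in each variable. At $\eta=\zeta+\mu_0$, where
$\mu_0$ is any weight of $F_\e$, only the terms with $w\mu_0=\e$ survive.
Thus
\begin{equation}\label{eqn:values}
\begin{split}
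p_f(\zeta+\mu_0,\zeta)&=\sum_{w\mu_0=\e}f(w\zeta)\,u(w\zeta),\\
p'_f(\zeta+\mu_0,\zeta)&=\sum_{w\mu_0=\e}f(w\zeta+\e)\,u'(w\zeta).
\end{split}
\end{equation}
By \eqref{eqn:BG}, for every polynomial $f$ we have an equality of operators
on ${\mathcal V}_2\otimes F_\e$:
\begin{equation}\label{eqn:equal}
p_{f_2}=p'_{f_1},\qquad\text{where}\quad
f_2(\zeta):=f(\zeta+\e)u'(\zeta),\quad f_1(\eta):=f(\eta)u(\eta-\e).
\end{equation}

\medskip
{\bf Step 2: two measures.}\enspace
Fix $v\in{\mathcal V}_1$ with $E_{\nu_1}v=0$, and
$y\in{\mathcal V}_2\otimes F_\e$. Expanding the product gives
$p_f=\sum_k(e_kf)^\natural(\zeta)\,z(\eta)^k$, with polynomials $e_k$
independent of $f$. Apply Lemma~\ref{lem:meas} to the components of the
vectors $\varphi(z^kv)\in{\mathcal V}_2\otimes F_\e$. We obtain a tame
measure $\beta$ on $X$ such that, for all $f$,
\begin{equation}\label{eqn:beta}
(p_f\varphi v,y)=\int f\,d\beta,\qquad
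\bigl(p_f(E_{\nu_2}\otimes1)\varphi v,y\bigr)=\int_{W\nu_2}f\,d\beta .
\end{equation}
Similarly $p'_f=\sum_k(e'_kf)^\natural(\eta)\,z'(\zeta)^k$. Since $\varphi$
is a $\g'$-homomorphism,
\[
(p'_f\varphi v,y)=\sum_k\bigl((e'_kf)^\natural v,\,y_k\bigr),\qquad
y_k:=\varphi^*\bigl(((z'^k)^*\otimes1)y\bigr)\in{\mathcal H}_1 ,
\]
where $(z'^k)^*\in{\mathfrak Z}(\g')$ is the formal adjoint of $z'^k$. By
Lemma~\ref{lem:meas}, this equals $\int f\,d\beta'$ for a tame measure
$\beta'$ on $X$. As $E_{\nu_1}v=0$, the measure $\beta'$ has no mass at any
point of $W\nu_1$.

\medskip
{\bf Step 3: comparison of atoms.}\enspace
Define a tame measure $\gamma$ on $Y$ by
\[
\int f\,d\gamma:=\int f(\zeta+\e)\,u'(\zeta)\,d\beta(\zeta)
-\int f(\eta)\,u(\eta-\e)\,d\beta'(\eta).
\]
It annihilates all polynomials by \eqref{eqn:equal}.
Proposition~\ref{prop:peak} gives $\gamma(W_\e\nu_1)=0$, that is,
\[
\int_{W_\e\nu_2}u'\,d\beta=0 .
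\]
Choose a polynomial $f$ that equals $u'$ on $W_\e\nu_2$ and vanishes on the
rest of $W\nu_2$. It does not depend on $y$, and $y$ ranges over a dense
subspace. So \eqref{eqn:beta} yields
\[
p_f(E_{\nu_2}\otimes1)\varphi v=0 .
\]
On $E_{\nu_2}{\mathcal V}_2\otimes F_\e$, the operator $p_f$ is the diagonal
action of the element $p_f(\cdot,\nu_2)$ of ${\mathfrak Z}(\g')$. By
\eqref{eqn:values}, its value at $\nu_1$ is
$|W_\e|\,u(\nu_2)u'(\nu_2)\ne0$. Hence it is invertible on the primary
component for $\nu_1$. That component of $(E_{\nu_2}\otimes1)\varphi v$ must
therefore vanish. \qed

\section{Proof of Theorem \ref{thm:disc}}

We return to the notation of Sections~\ref{sec:scheme} and \ref{sec:fg}, and
assume that $\{\Pi_\lambda\}$ is unitary.

\begin{proposition}\label{prop:deep}
Suppose that $\theta$ fixes $\Lambda'$ pointwise, and that $\xi$ satisfies
\eqref{eqn:deep} for $\e=\e_1,\dots,\e_s$. Then
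$\bigoplus\Md_{\lambda,\nu}$ is a quotient $A^H$-module of $M$.
\end{proposition}

\begin{proof}
Let $D$ be one of the generators $D_i$, of degree $(\mu,\e)$. Condition
\eqref{eqn:deep} also holds for $\xi+\nu$, for every $\nu\in\Lambda'^+$.

The map $\varphi_D$ in \eqref{eqn:phi} has an adjoint. Indeed, each of its
components $d\colon V_\lambda\to V_{\lambda+\mu}$ is a $K$-finite operator.
For $y\in V_{\lambda+\mu}$, the linear form $v\mapsto(dv,y)$ thus vanishes
on all but finitely many $K$-isotypic components, and these are
finite-dimensional.

Put $\nu_1=-\xi-\nu$ and $\nu_2=\nu_1-\e$. The kernel of
$M_{\lambda,\nu}\to\Md_{\lambda,\nu}$ is spanned by the classes of
$v\otimes u$ with $E_{\nu_1}v=0$ and $u\in\sigma_\nu$. The class of
$D(v\otimes u)$ in $\Md_{\lambda+\mu,\nu+\e}$ is the image of
$\bigl((E_{\nu_2}\otimes1)\varphi_Dv\bigr)\otimes u$ under the map
\[
\bigl((E_{\nu_2}V_{\lambda+\mu}\otimes F_\e)\otimes\sigma_\nu\bigr)_{\g',K'}
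\longrightarrow
\bigl(E_{\nu_2}V_{\lambda+\mu}\otimes\sigma_{\nu+\e}\bigr)_{\g',K'}
\]
induced by multiplication. On the left, only the primary component of
$E_{\nu_2}V_{\lambda+\mu}\otimes F_\e$ for $\nu_1$ contributes, because
$\sigma_\nu$ has infinitesimal character $-\nu_1$. That component of
$(E_{\nu_2}\otimes1)\varphi_Dv$ is zero by Theorem~\ref{thm:trans}. Hence
the kernel of $M\to\bigoplus\Md_{\lambda,\nu}$ is stable under $D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:disc}]
We argue by induction on the rank of $\Lambda'$. If $\pi_\nu$ is
unitarizable, then $\xi+\nu\in X$. The dominant weights $\Re\xi+\nu$ and
$\theta(\Re\xi+\nu)$ are then conjugate, hence equal. The
$\nu\in\Lambda'^+$ satisfying this equation form a finite union of
translates of $(\Lambda'^\theta)^+$, and $\md$ vanishes elsewhere. Passing
to these subfamilies, we may assume that $\theta$ fixes $\Lambda'$
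pointwise.

Let $R$ be the largest of the right-hand sides of \eqref{eqn:deep} for
$\e_1,\dots,\e_s$. Let $\Sigma$ be the set of simple roots not orthogonal to
$\Lambda'$. The set
\[
\{\nu\in\Lambda'^+:\langle\Re\xi+\nu,\alpha\rangle\ge R
\text{ for all }\alpha\in\Sigma\}
\]
is a finite union of translates $\nu_i+\Lambda'^+$. Moving the base of the
family to $\sigma_{\nu_i}$ changes neither $A$ nor $\Im\xi$. By
Proposition~\ref{prop:deep}, Theorem~\ref{thm:fg} and Lemma~\ref{lem:dim},
$\md$ is piecewise polynomial on $\Lambda^+\times(\nu_i+\Lambda'^+)$. This
settles the case $\Sigma=\emptyset$, and in particular the case of rank
zero.

For every remaining $\nu$, there is $\alpha\in\Sigma$ such that
$\langle\nu,\alpha\rangle$ takes one of finitely many values. The
$\nu\in\Lambda'^+$ with a prescribed value form a finite union of translates
of $(\Lambda'\cap\alpha^\perp)^+$. This lattice has smaller rank, so the
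induction hypothesis applies to each translate. We have covered
$\Lambda^+\times\Lambda'^+$ by finitely many sets on which $\md$ is
piecewise polynomial.
\end{proof}

\section{Further analysis of the branching laws}

\subsection{Finiteness of the discrete spectrum: proof of Corollary
\ref{cor:coset}}

Assertion (1) follows from Lemma~\ref{lem:cover} and
Theorem~\ref{thm:disc}. The set $\Disc_{\mathfrak c}(\Pi_\lambda|_{G'})$ is
nonempty exactly when $\lambda$ lies in the projection of some $S_i$, and
these projections are semilinear.

Let $(\lambda_j,\nu_j)$, $1\le j\le k$, be the linearly independent
generators of one $S_i$. If the $\lambda_j$ satisfy a nontrivial relation
with coefficients in $\N$, then every nonempty fiber of $S_i$ over
$\Lambda^+$ is infinite. Otherwise the $\lambda_j$ lie in an open
half-space. Then every fiber is finite, and $|\nu|=O(1+|\lambda|)$ on $S_i$.
Distinct members of a family have distinct infinitesimal characters, so (2)
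and (3) follow. \qed

\subsection{Universality of the walls}

\begin{theorem}\label{thm:fence}
Suppose that $\Lambda$ and $\Lambda'$ are generated by their dominant
elements. There exist finitely many rational hyperplanes through the origin
of $(\Lambda\oplus\Lambda')\otimes\R$, and a sublattice $\Gamma$ of finite
index, which depend only on $G_\C$, $G'_\C$, $\Lambda$, $\Lambda'$ and have
the following property.

For any two translation families with these lattices there is a constant $c$
such that $\ms$ is a polynomial, or is identically $\infty$, on the set of
points of $\Lambda^+\times\Lambda'^+$ that lie in a given chamber, in a
given coset of $\Gamma$, and at distance greater than $c$ from the
hyperplanes. If both families are unitary, the same holds for $\md$.
\end{theorem}

\begin{proof}
Choose the hyperplanes so that they contain the facets of the dominant cone
and every proper subspace spanned by some of $\gamma_1,\dots,\gamma_s$.
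Consider $p_S$ at points far from the hyperplanes. If the $\gamma_i$,
$i\in S$, do not span, then $p_S=0$ there. If they span and $p_S$ is finite,
then $p_S$ is a quasi-polynomial on each chamber. If they span and $p_S$ is
infinite on its support, that support agrees with the group generated by
these vectors in the chambers inside their cone, and is empty in the others.
Let $\Gamma$ be a common lattice of periods for all $S$.

A fixed translation does not change the chamber of a point far from the
hyperplanes. So the assertion for $\ms$ follows from Theorem~\ref{thm:fg}.

If $\{\pi_\nu\}$ is unitary, then $\theta$ fixes every $\Re\xi+\nu$, and
hence fixes $\Lambda'$. Choose one $\nu_1\in\Lambda'^+$ such that
$\xi+\nu_1$ satisfies \eqref{eqn:deep} for all the $\e_i$. The set
$\Lambda^+\times(\nu_1+\Lambda'^+)$ contains all dominant lattice points far
from the hyperplanes. On it, the same argument applies to $\md$ by
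Proposition~\ref{prop:deep}.
\end{proof}

\subsection{Triples with bounded multiplicities}

Let $G/G^\tau$ be a reductive symmetric space, and let $Q_\C$ be the
parabolic subgroup of $G_\C$ attached to it in \cite[Sect.~7]{K21}.
Kobayashi \cite{K22} proved that, if $G_\C/Q_\C$ is $G'_\C$-spherical, then
$\dim\Hom_{G'}(\Pi^\infty|_{G'},\pi^\infty)$ is bounded uniformly over all
irreducible $G^\tau$-distinguished $\Pi^\infty$ and all irreducible
$\pi^\infty$.

\begin{corollary}
Suppose that $G_\C/Q_\C$ is $G'_\C$-spherical. Let $\{\Pi_\lambda\}$ be a
translation family of discrete series representations for $G/G^\tau$, and
$\{\pi_\nu\}$ any translation family for $G'$. Then $\md$ and $\ms$ take
finitely many values, and each level set is defined by finitely many linear
inequalities and congruences.
\end{corollary}

\begin{proof}
The function $\ms$ is bounded by the theorem just quoted, and $\md\le\ms$. A
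polynomial that is bounded on a linear set is constant on it. Apply
Theorems~\ref{thm:disc} and \ref{thm:sm}.
\end{proof}

\end{document}
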